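\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate,1]{label=(\roman*)}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\wt}{wt}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\bK}{\mathbb K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\sT}{\mathsf T}
\newcommand{\sP}{\mathsf P}
\newcommand{\sG}{\mathsf G}
\newcommand{\sC}{\mathsf C}
\newcommand{\pt}{\mathsf p}
\newcommand{\ZGW}{\mathsf Z^{\mathsf{GW}}}
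\newcommand{\ZPT}{\mathsf Z^{\mathsf{PT}}}
\newcommand{\Kt}{\widetilde{\mathsf K}}
\newcommand{\Ahat}{\hat{\mathsf A}}
\newcommand{\Mbar}{\overline M}
\newcommand{\vir}{\mathrm{virt}}
\newcommand{\ri}{\mathrm i}

\title{Maps and Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The equivariant Gromov--Witten theory of a Calabi--Yau fivefold $\Tot_X\cL_4\oplus\cL_5$ is conjectured to agree with the K-theoretic stable pair theory of the threefold $X$. We show that, for every $X$, this equality follows from the cohomological descendent correspondence of Pandharipande and Pixton: their universal matrix carries the $\Ahat$-class of the moduli of pairs to the Hodge class of the fivefold. We then prove the equivariant descendent correspondence for any line bundle over any smooth projective surface, with no positivity assumption. As a result, the K-theoretic correspondence holds in all genera and all curve classes for local surfaces, for local curves of any genus, and for toric threefolds.
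\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $X$ be a smooth quasi-projective threefold with an action of a torus $\sT'$, and let $\cL_4,\cL_5$ be equivariant line bundles with $\cL_4\otimes\cL_5\cong K_X$. The fivefold $Z=\Tot_X\cL_4\oplus\cL_5$ has a volume form fixed by $\sT=\sT'\times\bC^\times_q$, where the last factor acts on the two bundles with weights $\epsilon$ and $-\epsilon$. We always assume that the $\sT'$-fixed loci of $X$ and of its moduli spaces are proper. A curve class $\beta$ then determines two series,
\begin{align}
 \ZGW_\beta&=\sum_{g\in\bZ}\int_{[\Mbar'_g(Z,\beta)]^{\vir}_{\sT}}1\,,\\
 \ZPT_\beta&=\sum_{n\in\bZ}(-1)^{n+(\cL_4,\beta)}\,q^{\,n+\frac12(\cL_4+\cL_5,\beta)}\,
 \chi_{\sT'}\bigl(P_n(X,\beta),\widetilde\cO_{\vir}\bigr)\,.
\end{align}
The first counts possibly disconnected stable maps with no contracted connected component. The second is the stable pair series of Nekrasov and Okounkov \cite{NO}, in which
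\[
 \widetilde\cO_{\vir}=\cO_{\vir}\otimes\bigl(K_{\vir}\otimes\det R\pi_*(\bF\otimes(\cL_4-\cL_5))\bigr)^{1/2}
\]
and $\bF$ is the universal sheaf. Both series should compute the index of M2-branes on $Z$. This leads to the conjecture
\begin{equation}\label{eq:main}
 \ch\ZPT_\beta=\ZGW_\beta\,,\qquad q=e^{\epsilon}\,,
\end{equation}
made by Brini and Schuler \cite{BS} for $Z=X\times\bC^2$ and stated in general in \cite[Conj.~1.7]{GPS} and \cite[Conj.~A]{HS}.

Beyond the unrefined limit, \eqref{eq:main} has been proved for the resolved conifold \cite{BS} and for strip geometries \cite{HS}, in both cases for special torus actions. Giacchetto, Pandharipande and Schuler \cite{GPS} derive the case of local curves in degree one from a conjectural formula for quintuple Hodge integrals.

We read \eqref{eq:main} degree by degree. Expand both sides into components homogeneous in the equivariant parameters of $\sT'$, with $q$ and $\epsilon$ held fixed. We say that the \emph{K-theoretic correspondence} holds for $(X,\beta)$ if, for all $\cL_4,\cL_5$, each component of the left-hand side is a rational function of $q^{1/2}$ whose expansion at $q=e^\epsilon$ is the same component of the right-hand side.

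\begin{thm}\label{thm:main}
The K-theoretic correspondence holds in every curve class for
\begin{enumerate}
 \item $X=\Tot_SL$, where $L$ is any line bundle on any smooth projective surface,
 \item $X=\Tot_C\cL_2\oplus\cL_3$, where $C$ is a smooth projective curve of any genus,
 \item every smooth quasi-projective toric threefold $X$.
\end{enumerate}
Here $\sT'$ acts fiber-wise in the first two cases and through the dense torus in the third.
\end{thm}

In particular, the refined Gromov--Witten theory of $K_S$ is computed by stable pairs for every surface $S$, including surfaces of general type.

The conjecture in \cite{GPS} also asserts that $\ZPT_\beta$ is rational in $q$ \emph{before} the Chern character is expanded. That is a statement about stable pairs alone, and we do not prove it. Whenever it holds, clearing denominators shows that our identity is the conjectured one.

\subsection{Descendents \& K-theory}
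Pandharipande and Pixton \cite{PP14,PP17} constructed a universal transformation $\Phi\mapsto\overline\Phi$ of descendent insertions, and conjectured that it turns cohomological stable pair invariants of a threefold into Gromov--Witten invariants of the same threefold. This \emph{descendent correspondence} is recalled in \eqref{eq:desc}. Although it involves neither fivefolds nor K-theory, it implies \eqref{eq:main}.

\begin{thm}\label{thm:reduction}
For every threefold $X$ as above and every $\beta$, the $\sT'$-equivariant descendent correspondence for $(X,\beta)$ implies the K-theoretic correspondence for $(X,\beta)$.
\end{thm}

The proof is in Section~\ref{sec:hodge}. By Riemann--Roch, each side of \eqref{eq:main} is a descendent series of $X$ with a universal insertion. We show that the two insertions match, without computing the transformation. A discrepancy would contribute multiple polylogarithms to the higher genus potentials of the resolved conifold, which are algebraic functions. The only discrepancies that escape this test have the shape of Mumford's formula for the Chern character of the Hodge bundle, and these are excluded in degree one.

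\subsection{Local surfaces \& local curves}
The descendent correspondence is known for toric threefolds \cite{PP14} and, for even classes, on Fano and Calabi--Yau complete intersections \cite{PP17}. Pardon \cite{Par} proved the correspondence for primary insertions, in families, provided $c_1$ is non-negative on the curves involved. He lists descendents and negative curves as the cases his method leaves open. We treat both for local surfaces.

\begin{thm}\label{thm:desc}
The equivariant descendent correspondence holds for all insertions and all curve classes on the threefolds \textup{(i)} and \textup{(ii)} of Theorem~\ref{thm:main}.
\end{thm}

The surface case is the main point. Geometries fibered over a curve are also studied, by degeneration to genus zero, in \cite{PP17}. Theorem~\ref{thm:main} follows from Theorems~\ref{thm:reduction} and~\ref{thm:desc} together with \cite{PP14}.

In Section~\ref{sec:blowup} we trade descendents for blow-ups of the surface at moving points. In Section~\ref{sec:surfaces} we twist $L$ until Pardon's theorem applies to these blow-ups, and undo the twist by a linear recurrence. The triangular comparison of absolute and relative invariants used there comes from \cite{MP,HLR}, and the tube operators from \cite{BP,OP}.

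\subsection{Consequences}
Theorem~\ref{thm:desc} removes the hypothesis from the Gromov--Witten formulas of Kool and Thomas for $K_S$ with $S$ of general type \cite[\S13]{KT}. Theorem~\ref{thm:main} turns known stable pair formulas into Gromov--Witten formulas. With the degree-one formula \cite[Cor.~5.1.19]{Ok} it proves the case $n=1$ of \cite[Conj.~1.1]{GPS}, so that \cite[Thm.~1.6]{GPS} holds unconditionally. For a local surface or curve, it also shows that the stable pair theories given by the different choices of $X\subset Z$ all compute one Gromov--Witten series.

\subsection*{Notation}
An \emph{insertion} is a linear combination of monomials $\Phi=\prod_{i\in I}\tau_{\alpha_i-1}(\gamma_i)$, with $\gamma_i$ in the localized equivariant cohomology of $X$. The monomial has \emph{size} $|\Phi|=\sum\alpha_i$ and \emph{length} $|I|$. For maps $\tau_k(\gamma)=\psi^k\mathrm{ev}^*\gamma$, and for pairs $\tau_k(\gamma)=\pi_*(\ch_{k+2}(\bF)\gamma)$. Koszul signs are suppressed. With $d_\beta=\int_\beta c_1(X)$, we set
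\begin{gather*}
 \langle\Phi\rangle^X_\beta=\sum_gu^{2g-2}\int_{[\Mbar'_{g,I}(X,\beta)]^{\vir}}\Phi\,,\qquad
 \sG_\beta(X;\Phi)=(-\ri u)^{d_\beta}\langle\Phi\rangle^X_\beta\,,\\
 \sP_\beta(X;\Phi)=q^{-d_\beta/2}\sum_n(-q)^n\int_{[P_n(X,\beta)]^{\vir}}\Phi\,.
\end{gather*}
We put $\epsilon=\ri u$ and $\varsigma(x)=2\sinh(x/2)$. Our $q$ is the $-q$ of \cite{PP14,Par}.

Write $\tau_{\alpha}(\Delta_*\gamma)$ for the insertion $\prod_i\tau_{\alpha_i-1}$ evaluated on the K\"unneth decomposition of the push-forward of $\gamma$ along the small diagonal. Then
\begin{equation}\label{eq:bar}
 \overline\Phi=\sum_{P}\prod_{U\in P}\sum_{\hat\alpha}
 \tau_{\hat\alpha}\Bigl(\Delta_*\bigl(\Kt_{\alpha_U,\hat\alpha}\textstyle\prod_{i\in U}\gamma_i\bigr)\Bigr)\,,
\end{equation}
where $P$ runs over set partitions of $I$ and $\hat\alpha$ over non-empty partitions. We call the factors of a summand its \emph{blocks}. The entries $\Kt_{\alpha,\hat\alpha}\in\bC(\!(u)\!)[c_1,c_2,c_3]$ are homogeneous polynomials in the Chern classes of $X$, and by \cite{PP14}
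\begin{equation}\label{eq:degK}
 \deg\Kt_{\alpha,\hat\alpha}=|\alpha|-|\hat\alpha|-2\ell(\alpha)-\ell(\hat\alpha)+3\,,\qquad
 \Kt_{(k),(k)}=(\ri u)^{1-k}\,.
\end{equation}
Every non-zero entry other than $\Kt_{(k),(k)}$ therefore has $|\hat\alpha|<|\alpha|$. The descendent correspondence states that, for all $\Phi$, the series $\sP_\beta(X;\Phi)$ is rational in $q^{1/2}$ and
\begin{equation}\label{eq:desc}
 \sP_\beta(X;\Phi)=\sG_\beta(X;\overline\Phi)\,,\qquad q^{1/2}=e^{\ri u/2}\,.
\end{equation}
It holds equivariantly for all smooth quasi-projective toric threefolds \cite{PP14}; see also the statement in \cite[\S0.4]{PP17}.

We use virtual localization \cite{GP}, quantum Riemann--Roch \cite{FP,CG} and the degeneration formulas \cite{Li,LW,MPT}. These come from identities of virtual classes, and we apply them equivariantly and over a smooth base.

\section{Hodge classes and the \texorpdfstring{$\Ahat$}{A-hat}-class}\label{sec:hodge}

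This section proves Theorem~\ref{thm:reduction}. We first write both sides of \eqref{eq:main} as descendent series of $X$. We then compare the two insertions on rational local curves.

\subsection{Local expressions}
Put $l_i=c_1^{\sT'}(\cL_i)$ and $l=\frac12(l_4-l_5)$, so that $l_4=l-\frac12c_1$ and $l_5=-l-\frac12c_1$. Grade the ring $\bC(\!(u)\!)[c_1,c_2,c_3,l,\tau_0,\tau_1,\dots]$ by $\deg c_i=i$, $\deg l=1$ and $\deg\tau_k=k+2$. A \emph{local expression} is a formal sum $f=\sum_{j\ge1}f_j$, where $f_j$ is homogeneous of degree $j+3$ and lies in the ideal generated by the $\tau_k$. It defines an insertion $f[X]$ by the rule
\[
 P(c_1,c_2,c_3,l)\,\tau_{\alpha_1-1}\cdots\tau_{\alpha_n-1}\longmapsto\tau_\alpha(\Delta_*P)\,.
\]
Inserting $f_j[X]$ raises the equivariant degree of an invariant by $j$. If $X$ is toric, then
\begin{equation}\label{eq:toric}
 f[X]=\sum_{p\in X^{\sT'}}\frac{f(p)}{c_3(p)}\,,
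\end{equation}
where $f(p)$ is obtained by restricting $c_i$ and $l$ to $p$ and replacing $\tau_k$ by $\tau_k([p])$.

We will use the following observation twice. Take a product of small diagonals, identify some of the markings, multiply by Chern classes, and then integrate out some markings or push them forward along further diagonals. Since $\Delta_{12}\Delta_{23}=\Delta_{123}$ and $\Delta_{12}^2=c_3\Delta_{12}$, each connected component of this diagram with a remaining marking gives a small diagonal times a universal polynomial. A sum over all diagrams built on an exponential is the exponential of the sum over connected diagrams.

\begin{prop}\label{prop:local}
There are local expressions $f^0$, $f$ and $h$, independent of $X$, $\cL_4$, $\cL_5$ and $\beta$, such that
\begin{gather*}
 \ch\ZPT_\beta=(-1)^{(\cL_4,\beta)}\,\sP_\beta\bigl(X;e^{f^0[X]}\bigr)\,,\qquad \overline{e^{f^0[X]}}=e^{f[X]}\,,\\
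 \ZGW_\beta=(-1)^{(\cL_4,\beta)}\,\sG_\beta\bigl(X;e^{h[X]}\bigr)\,.
\end{gather*}
For odd $j$, both $f_j$ and $h_j$ vanish at $l=0$.
\end{prop}

\begin{proof}
By virtual Riemann--Roch \cite{FG},
\[
 \ch\chi_{\sT'}(P_n,\widetilde\cO_{\vir})=\int_{[P_n]^{\vir}}\Ahat(T^{\vir})\,
 \exp\Bigl(\tfrac12c_1\bigl(R\pi_*(\bF\otimes(\cL_4-\cL_5))\bigr)\Bigr)\,.
\]
Since $(e^{l_4}-e^{l_5})\,\mathrm{td}(X)=2\sinh(l)\Ahat(T_X)$, the exponent equals $\tau_1(l)$. Moreover $T^{\vir}=R\pi_*(\bF+\bF^\vee-\bF\otimes\bF^\vee)$, and $\log\Ahat$ is a linear combination of the $\ch_{2k}$ with $k\ge1$. Grothendieck--Riemann--Roch thus writes the integrand as $e^{f^0[X]}$, where $f^0-l\tau_1$ has components only for even $j$. The observation above, applied to \eqref{eq:bar}, gives $f$. The bar preserves degrees by \eqref{eq:degK}, which gives the parity of $f$.

For maps we localize with respect to $\bC_q^\times$. The integrand on $\Mbar'_g(X,\beta)$ is
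\begin{equation}\label{eq:twist}
 \epsilon^{-\chi_4}(-\epsilon)^{-\chi_5}
 \exp\sum_{k\ge1}\frac{(k-1)!}{\epsilon^{k}}\Bigl((-1)^k\ch_k(R\pi_*\cL_4)+\ch_k(R\pi_*\cL_5)\Bigr)\,,
\end{equation}
where $\pi$ is now the universal curve and $\chi_i=1-g+(\cL_i,\beta)$. The prefactor equals $(-1)^{(\cL_4,\beta)}(-\ri u)^{d_\beta}u^{2g-2}$.

Allow contracted connected components for a moment. By \cite[Thm.~1]{CG}, the exponential in \eqref{eq:twist} changes the total descendent potential by the quantization of a multiplication operator built from $l_4$ and $l_5$. At the origin, this amounts to a translation of the descendent variables, the exponential of a second-order operator supported on the diagonal, and a factor independent of $\beta$. Up to this factor, the twist is therefore the insertion $e^{h^0[X]}$ for a local expression $h^0$ that is at most quadratic in the $\tau_k$.

A contracted connected component with $n$ markings has virtual class $e(\mathbb E^\vee\boxtimes T_X)$ on $\Mbar_{g,n}\times X$. It identifies its markings, multiplies by a universal polynomial in the $c_i$, and integrates the markings out. Connected diagrams with a marking on a non-contracted component sum to a local expression $h$. The other diagrams give a factor independent of $\beta$. Dividing by the series for $\beta=0$ removes both factors, and also removes the contracted connected components from the twisted theory. This proves the formula for $\ZGW_\beta$. At $l=0$ the terms of \eqref{eq:twist} with odd $k$ cancel, which gives the parity of $h$.
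\end{proof}

Theorem~\ref{thm:reduction} is now a consequence of the following universal identity.

\begin{thm}\label{thm:universal}
We have $f=h$.
\end{thm}

\begin{example}
One has $\overline{\tau_1(\gamma)}=\epsilon^{-1}(\tau_1(\gamma)+\tau_0(c_1\gamma))$, so $f_1=\epsilon^{-1}l(\tau_1+c_1\tau_0)$. Applying Grothendieck--Riemann--Roch to the term $k=1$ of \eqref{eq:twist} gives the same value for $h_1$.
\end{example}

For the rest of the section, suppose that $f\ne h$, and let $j$ be minimal with $f_j\ne h_j$. Write
\begin{equation}\label{eq:lead}
 (f_j-h_j)\big|_{\tau_k\mapsto u^{-2}\tau_k}=u^r\,\Omega+O(u^{r+1})\,,\qquad
 0\ne\Omega\in\bC[c_1,c_2,c_3,l,\tau_0,\tau_1,\dots]\,.
\end{equation}
If $X$ is toric, then \eqref{eq:desc} holds, and hence
\begin{equation}\label{eq:diff}
 (-1)^{(\cL_4,\beta)}\bigl(\ch\ZPT_\beta-\ZGW_\beta\bigr)
 =\sG_\beta\bigl(X;(f_j-h_j)[X]\bigr)+\text{terms of higher degree}\,.
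\end{equation}

\subsection{The resolved conifold}
Let $X=\Tot_{\bP^1}\cO(-1)^{\oplus2}$. Its tangent weights at the fixed points $0$ and $\infty$ are
\[
 s=(s_1,s_2,s_3)\,,\qquad\sigma(s)=(-s_1,\,s_2+s_1,\,s_3+s_1)\,.
\]
We take $\cL_4,\cL_5$ of degree zero, with $l$ an independent equivariant parameter, and set $\bK=\bC(s_1,s_2,s_3,l)$. For $p\in\{0,\infty\}$, let
\[
 a^p_k=\sum_{d\ge1}Q^d\int_{[\Mbar_{0,1}(X,d)]^{\vir}}\tau_k([p])
\]
be the connected genus-zero one-point series. We also need the polynomials
\[
 \rho_{2k}=\tau_{2k}+\frac12\sum_{i+i'=2k-2}(-1)^i\tau_i\tau_{i'}\,,\qquad k\ge0\,.
\]
Together with the $\tau_{2k+1}$, they freely generate $\bC[\tau_0,\tau_1,\dots]$. The next two statements are proved in Appendix~\ref{sec:conifold}.

\begin{prop}\label{prop:algebraic}
In every homogeneous component of
\[
 \log\sum_{d\ge0}Q^d\ch\ZPT_d-\log\sum_{d\ge0}Q^d\ZGW_d\,,
\]
the coefficient of each power of $u$ is algebraic over $\bK(Q)$.
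\end{prop}

\begin{prop}\label{prop:polylog}
We have $\rho_{2k}(a^0)/c_3(0)+\rho_{2k}(a^\infty)/c_3(\infty)=0$. The series $\rho_{2k}(a^0)$, $a^0_{2k+1}$ and $a^\infty_{2k+1}$, for $k\ge0$, are algebraically independent over $\bK(Q)$.
\end{prop}

\begin{lem}\label{lem:mumford}
There are polynomials $P_k$ such that $\Omega=\sum_kP_k(c_1,l)\,\rho_{2k}$.
\end{lem}

\begin{proof}
By \eqref{eq:diff}, the component of degree $j$ in Proposition~\ref{prop:algebraic} is the disconnected series with insertion $(f_j-h_j)[X]$, divided by the series with no insertion. For a monomial insertion, this ratio is a sum over set partitions of products of connected series. Its lowest power of $u$ occurs when every marking lies on its own genus-zero component. By \eqref{eq:toric} and \eqref{eq:lead}, the coefficient of $u^r$ is
\begin{equation}\label{eq:conifoldtest}
 \frac{\Omega(s,l;a^0)}{c_3(s)}+\frac{\Omega(\sigma(s),l;a^\infty)}{c_3(\sigma(s))}\,.
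\end{equation}
This series is algebraic over $\bK(Q)$. It is also a polynomial without constant term in the independent series of Proposition~\ref{prop:polylog}, so that polynomial is zero.

Write $\Omega$ in the generators $\rho_{2k}$ and $\tau_{2k+1}$. Since $a^0_{2k+1}$ can occur only in the first term of \eqref{eq:conifoldtest}, no $\tau_{2k+1}$ occurs in $\Omega$. Let $P$ be the coefficient of a product of $m\ge1$ of the $\rho_{2k}$, and put $\widetilde P=c_3^{m-1}P$. The vanishing of \eqref{eq:conifoldtest} gives $\widetilde P\circ\sigma=(-1)^{m-1}\widetilde P$. As $\widetilde P$ is symmetric in $s$, it is invariant under the square of
\[
 s\longmapsto(s_2+s_1,\,s_3+s_1,\,-s_1)\,.
\]
This square is the translation $s\mapsto(s_1+c_1,s_2,s_3-c_1)$. A polynomial invariant under this translation and its permutations depends only on $c_1$ and $l$. For $m>1$, divisibility by $c_3$ then forces $\widetilde P=0$.
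\end{proof}

\subsection{Degree one}
For integers $a$ and $b$, take
\[
 X=\Tot_{\bP^1}\cO(-2)\oplus\cO(b)\,,\qquad\deg\cL_4=a\,,\qquad\deg\cL_5=-a-b\,,\qquad\beta=[\bP^1]\,.
\]
If $(s_1,s_2,s_3)$ and $l$ are the weights at $0$, then those at $\infty$ are $(-s_1,s_2+2s_1,s_3-bs_1)$ and $l-(a+\frac b2)s_1$. Let $N_0$ be the genus-zero invariant of $X$ without insertions. By localization, each coefficient of \eqref{eq:diff} divided by $N_0$ lies in $\bC[s_1^{\pm1},s_2,s_3,l]$.

\begin{lem}\label{lem:degreeone}
The series $(\ch\ZPT_\beta-\ZGW_\beta)/N_0$ vanishes at $s_2=-s_1$.
\end{lem}

\begin{proof}
The series $\ch\ZPT_\beta$ equals the equivariant $\Ahat$-genus of $\Mbar_0(Z,\beta)$, by \cite[\S5.1]{NO} and \cite[Cor.~5.1.19]{Ok}. For $\bP^1$ with its full torus, this is the $q$-binomial theorem at the two fixed points. By \cite[\S2.1]{GPS}, the series $\ZGW_\beta$ is its genus-zero term times two normalized one-pointed quintuple Hodge series. It equals the same $\Ahat$-genus whenever both Hodge series are given by the formula of \cite[Thm.~1.3]{GPS}. That formula is proved when two tangent weights are opposite \cite[Thm.~1.5(i)]{GPS}. At $s_2=-s_1$, this is the case at both fixed points.
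\end{proof}

\subsection{Proof of Theorems~\ref{thm:universal} and~\ref{thm:reduction}}
In degree one the domain is connected. By \eqref{eq:lead}, the lowest possible power of $u$ in $\langle(f_j-h_j)[X]\rangle_\beta$ is $u^r$, and it receives contributions only from the part of $\Omega$ linear in the $\tau_k$, in genus zero. The genus-zero invariant of $\tau_{2k}([p])/c_3(p)$ is $N_0s_1^{2k-1}$ for $p=0$ and $-N_0s_1^{2k-1}$ for $p=\infty$. Lemmas~\ref{lem:mumford} and~\ref{lem:degreeone} therefore give
\[
 \sum_ks_1^{2k}P_k(s_3,l)=\sum_ks_1^{2k}P_k\bigl(s_3-bs_1,\;l-(a+\tfrac b2)s_1\bigr)
\]
for all integers $a$ and $b$. The left-hand side is thus independent of $s_3$ and $l$, so every $P_k$ is constant. By homogeneity, $\Omega$ is a non-zero constant multiple of a single $\rho_{2k}$, and $j+3=2k+2$. Then $j$ is odd and $\Omega$ does not vanish at $l=0$. This contradicts Proposition~\ref{prop:local}, so $f=h$.

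If \eqref{eq:desc} holds for $(X,\beta)$, we apply it to each homogeneous component of $e^{f^0[X]}$. Proposition~\ref{prop:local} then gives \eqref{eq:main}.\qed

\section{Blowing up a point}\label{sec:blowup}

We now prepare the proof of Theorem~\ref{thm:desc} by establishing a blow-up formula that holds for maps and pairs simultaneously. It is derived for maps from a dimension count, and transferred to pairs using the toric correspondence.

\subsection{Families of local surfaces}
By a \emph{family of surfaces} we mean a smooth projective morphism $\cS\to B$ of relative dimension two, with $B$ smooth and projective, and with trivial monodromy on the cohomology of the fibers. Then $H^*(\cS)$ is free over $H^*(B)$, and the relative K\"unneth formula holds.

Let $X=\Tot_\cS L$, with $\bC^\times$ scaling the fibers. By homogeneity we may set the equivariant parameter to $1$. The equivariant class $t=1+c_1(L)$ is then a unit. Chern classes, diagonals and virtual classes are taken relative to $B$, so that $\Delta_X=t\,\Delta_\cS$ and all invariants take values in $H^*(B)$. Put
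\[
 \Bbbk=\bC(\!(q^{1/2})\!)\otimes_{\bC(q^{1/2})}\bC(\!(u)\!)\,,\qquad\Lambda=H^*(B)(\!(u)\!)\,,
\]
and define
\[
 \delta_\beta(X;\Phi)=\sP_\beta(X;\Phi)\otimes1-1\otimes\sG_\beta(X;\overline\Phi)\in H^*(B)\otimes\Bbbk\,.
\]
In $\Bbbk$ we have $x\otimes1=1\otimes y$ if and only if $x$ is rational with expansion $y$. Hence \eqref{eq:desc}, including rationality, is the statement $\delta_\beta=0$. We extend $\delta_\beta$ linearly over $\Lambda$. It commutes with base change.

Let $p$ be a section of $\cS\to B$, with normal bundle $T_p$. Write $L_p=p^*L$, and let $\pt=t\,[p]$ be the class of the section in $X$. Let $\cS'$ be the blow-up along $p$, with exceptional divisor $E$. Omitting pull-backs, we set
\[
 X'_a=\Tot_{\cS'}L(-aE)\,,\qquad\beta_m=\beta-mE\,,\qquad a,m\in\bZ\,.
\]

\begin{prop}\label{prop:blowup}
Fix $\beta$ and $m$.
\begin{enumerate}
\item For every insertion $\Phi'$ on $\cS'$ there is an insertion $\Phi^*$ on $\cS$ such that
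\[
 \delta_{\beta_m}(X'_a;\Phi')=(-\ri u)^{-(a+1)m}\,\delta_\beta(X;\Phi^*)\,.
\]
The size of $\Phi^*$ is bounded independently of $a$ and $L$. Its coefficients lie in $H^*(B)[a](\!(u)\!)$, and it depends on $L$ only through a polynomial in $c_1(L_p)$.
\item Let $m\ge0$, and let $\Phi$ be a monomial insertion on $\cS$. A finite $\Lambda$-linear combination of the $\delta_{\beta_{m'}}(X'_0;\Phi)$, with $m'\ge m$, equals
\[
 \delta_\beta\bigl(X;\;\Phi\cdot R^{(m)}(\pt)+\text{terms of size less than }|\Phi|+m\bigr)\,.
\]
Here $R^{(0)}=1$. For $m\ge1$, $R^{(m)}(\pt)$ is a polynomial in the $\tau_k(\pt)$ of size at most $m$, in which the coefficient of $\tau_{m-1}(\pt)$ is a unit of $\Lambda$.
\end{enumerate}
\end{prop}

\subsection{Stable maps}\label{sec:maps}
Let $W$ be the total space of $L_p$ over the $\bP^2$-bundle $\bP(T_p\oplus\cO)$. Let $W'_a$ be obtained from $W$ and its zero section as $X'_a$ is obtained from $X$ and $p$. Deformation to the normal cone of $p$ gives degenerations
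\[
 X\rightsquigarrow X'_0\cup_DW\,,\qquad X'_a\rightsquigarrow X'_0\cup_DW'_a\,,\qquad D=\bP(T_p)\times_BL_p\,.
\]
Relative conditions along $D$ are weighted partitions $\eta=\{(\mu_i,H^{b_i})\}$, where $H$ is the hyperplane class and $b_i\in\{0,1\}$. Put
\[
 e(\eta)=\sum_i\mu_i\,,\qquad\wt(\eta)=\sum_i(2\mu_i-b_i)\,.
\]
The rule $(\mu,b)\mapsto2\mu-b$ identifies the $\eta$ of weight $n$ with the partitions of $n$. Let $\ell$ be the class of a line in $\bP^2$. For an insertion $\Theta$, let $\sC(\Theta)$ be the function sending $\eta$ to the relative series of $W/D$ in class $e(\eta)\ell$. Define $\sC'_m(\Theta)$ in the same way from $W'_a/D$ and the class $e(\eta)\ell-mE$.

For $\Phi=\prod_{i\in I}\tau_{k_i}(\gamma_i)$ and $J\subset I$, write
\[
 \Phi_J=\prod_{i\in J}\tau_{k_i}(\gamma_i)\,,\qquad\Theta_J=\prod_{i\in J}\tau_{k_i}(1)\,,\qquad\gamma_J=\prod_{i\in J}p^*\gamma_i\,.
\]
Call an insertion $\Psi$ \emph{exceptional} if it is a polynomial in the $\tau_k(E^n)$ with $n\ge1$. For such $\Psi$ and any polynomial $R$ in the $\tau_k$, the degeneration formula reads
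\begin{equation}\label{eq:degen}
\begin{split}
 \langle\Phi\,R(\pt)\rangle^X_\beta&=\sum_{J\subset I}\gamma_J\,\bigl(v(\Phi_{I\setminus J}),\,\sC(\Theta_JR(\pt))\bigr)\,,\\
 \langle\Phi\,\Psi\rangle^{X'_a}_{\beta_m}&=\sum_{J\subset I}\gamma_J\,\bigl(v(\Phi_{I\setminus J}),\,\sC'_m(\Theta_J\Psi)\bigr)\,.
\end{split}
\end{equation}
The vector $v$ collects the relative series of $X'_0/D$ in the classes $\beta-eE$, and is the same in both lines. We fix $e_0$ such that these classes are not effective for $e>e_0$.

\subsubsection{The dimension count}
Suppose that $a=0$. Then $\sC$ and $\sC'_m$ are specializations of equivariant invariants with coefficients in $\bC[s_1,s_2,t^{\pm1}]$, where $s_1,s_2$ are the Chern roots of $T_p$. In this section, $\deg$ is the complex cohomological degree in the surface directions, so $\deg t=0$ and $\deg\pt=2$.

A function $F$ of $\eta$ has \emph{weight at most $n$} if $\deg F(\eta)+\wt(\eta)\le n$ for all $\eta$. In particular, it vanishes when $\wt(\eta)>n$. The weight of a term $P(s_1,s_2,t)\prod_i\tau_{k_i}$ is $\deg P$ plus its size. For $\Theta=\prod_{i=1}^n\tau_{k_i}(\gamma_i)$, set $\|\Theta\|=\sum_i(k_i+\deg\gamma_i)$.

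\begin{lem}\label{lem:weight}
Let $\kappa$ be the connected unmarked series of $W'_0/D$ in class $E$, and put $\widehat\sC_m=\sum_{i\ge0}\frac{(-\kappa)^i}{i!}\sC'_{m+i}$.
\begin{enumerate}
 \item The weight of $\sC(\Theta)$ is at most $\|\Theta\|-n$, and that of $\widehat\sC_m(\Theta)$ is at most $m+\|\Theta\|$.
 \item For every $n$, the map $R\mapsto\sC(R(\pt))$ is a bijection from polynomials of weight at most $n$ to functions of weight at most $n$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider connected relative maps to the surface, of genus $g$ and class $e\ell-mE$, with $n$ markings and $c$ contact points. For $W$ we take $m=0$. The virtual dimension is $g-1+2e-m+n+c$. The direction of $L_p$ contributes a Hodge class of degree at most $g$. So the contribution $F$ of such maps satisfies
\begin{equation}\label{eq:dim}
 \deg F(\eta)+\wt(\eta)\le m+\|\Theta\|-n+1-c\,.
\end{equation}
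On $W$ we always have $c\ge1$, which gives the first bound. On $W'_0$ the right-hand side is at most $m+\|\Theta\|$ unless $n=c=0$. In that case \eqref{eq:dim} forces the class to be $E$. Passing from $\sC'_m$ to $\widehat\sC_m$ removes exactly these components, which proves (i).

For (ii), let $R=\prod_i\tau_{\alpha_i-1}$. By (i), $\sC(R(\pt))$ has weight at most $|\alpha|$. If $\wt(\eta)=|\alpha|$, every component must have $c=1$ and attain equality in \eqref{eq:dim}, so it carries a marking. Thus $\eta$ has at most $\ell(\alpha)$ parts, with equality only when $\eta$ corresponds to $\alpha$. The map is therefore triangular. Its diagonal entries are, up to automorphism factors, products of series with one marking and one contact point. Each of these is a power of $t$ times an element of $\bC(\!(u)\!)$, whose genus-zero coefficient is the relative invariant
\[
 \bigl\langle\tau_{2\mu-1-b}(\mathrm{pt})\,\big|\,(\mu,H^b)\bigr\rangle^{\bP^2/\bP^1}_{0,\mu}=\frac{\mu^b}{(\mu!)^2}
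\]
computed in \cite[\S7]{HLR}. So the diagonal entries are units.
\end{proof}

\subsubsection{The blow-up formula}
By Lemma~\ref{lem:weight}(ii), we can solve the equations
\begin{equation}\label{eq:solve}
 \sC'_m(\Theta_J\Psi)=\sum_{J=J_1\sqcup J_2}\sC\bigl(\Theta_{J_1}R_{J_2}(\pt)\bigr)
\end{equation}
on all $\eta$ with $e(\eta)\le e_0$, by induction on $|J|$ and for any $a$. We make the solution unique by requiring $\sC(R_J(\pt))$ to vanish for $e(\eta)>e_0$. Then \eqref{eq:degen} gives
\begin{equation}\label{eq:GWblowup}
 \langle\Phi\,\Psi\rangle^{X'_a}_{\beta_m}=\sum_{J\subset I}\gamma_J\,\langle\Phi_{I\setminus J}\,R_J(\pt)\rangle^X_\beta\,.
\end{equation}
Each $R_J$ has size at most $2e_0$. The parameter $a$ enters $\sC'_m$ only through the Chern classes of $R\pi_*L_p(-aE)$, which are polynomial in $a$ by Grothendieck--Riemann--Roch. So $R_J$ has coefficients in $H^*(B)[a](\!(u)\!)$. It is polynomial in the nilpotent class $c_1(L_p)$.

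For $a=0$ there is a second version. Replace $\sC'_m$ by $\widehat\sC_m$, and solve \eqref{eq:solve} on all $\eta$. By Lemma~\ref{lem:weight} and induction, the solutions $\widehat R_J$ exist and
\begin{equation}\label{eq:bound}
 \widehat R_J\ \text{ has weight at most }\ m+\|\Psi\|+\sum_{i\in J}k_i\,.
\end{equation}
They satisfy \eqref{eq:GWblowup} with left-hand side $\sum_i\frac{(-\kappa)^i}{i!}\langle\Phi\Psi\rangle^{X'_0}_{\beta_{m+i}}$. We call this the \emph{normalized} formula.

\begin{lem}\label{lem:unit}
Let $m\ge1$ and $\Psi=1$. The coefficient of $\tau_{m-1}$ in $\widehat R_\varnothing$ is a unit.
\end{lem}

\begin{proof}
By \eqref{eq:bound} and homogeneity, this coefficient is a power of $t$ times an element of $\bC(\!(u)\!)$. It suffices to show that it is non-zero. Evaluating \eqref{eq:solve} on the empty partition shows that $\widehat R_\varnothing$ has no constant term.

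Apply the normalized formula equivariantly on $\bP^2\times\bC$, in class $\mu\ell$ with $1\le\mu\le m$. Let $p'$ be the other fixed point on the invariant line whose tangent weight at $p$ is $s_1$, and take $\Phi=\sum_k\tau_k([p'])z^{-k-1}$. In each genus, both sides are rational in $z$. We take the residue at $z=x$, where $x=s_1/\mu$. This selects the fixed maps whose marking at $p'$ is the end of an edge of degree $\mu$ over that line.

On $\bP^2$ this edge exhausts the degree, so all other markings lie at its end over $p$. After division by the edge factor, a monomial $\tau_{k_1}\cdots\tau_{k_n}$ of $\widehat R_\varnothing$ contributes
\[
 (s_1s_2t)^n\sum_{g\ge0}u^{2g}\int_{\Mbar_{g,n+1}}
 \frac{e\bigl(\mathbb E^\vee\otimes(T_p\oplus L_p)\bigr)\,\psi_1^{k_1}\cdots\psi_n^{k_n}}{x\,(x-\psi_{n+1})}\,.
\]
This is divisible by $s_2^n$. For $n=1$ its genus-zero term is $s_1s_2t\,(-x)^{k_1}/x$.

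On the blow-up the edge has class $\mu(\ell-E)$. If $\mu<m$, the remaining class is not effective and the residue is zero. If $\mu=m$, no class remains. The normal bundle of the line has dropped from $\cO(1)$ to $\cO$, so the residue divided by the same edge factor is $\prod_{i=0}^{m-1}(s_2-ix)\cdot(1+O(u^2))$.

We compare coefficients of $s_2^1$. Let $\sum_kb_k\tau_k$ be the linear part of $\widehat R_\varnothing$ at $s_2=0$, and put $b(\psi)=\sum_kb_k\psi^k$. The case $\mu=m$ shows that $b\ne0$. Let $b^0$ be its leading coefficient in $u$. The cases $\mu<m$ give $b^0(-s_1/\mu)=0$. By \eqref{eq:bound}, $b^0$ has degree at most $m-1$ in $(s_1,\psi)$. It is therefore a non-zero multiple of $\prod_{\mu=1}^{m-1}(s_1+\mu\psi)$, and $b_{m-1}\ne0$.
\end{proof}

\subsection{The correspondence matrix}
Since $H^*(\cS')=H^*(\cS)\oplus H^*(B)E$, it suffices in Proposition~\ref{prop:blowup} to treat $\Phi'=\Phi\Psi$, with $\Phi$ as above and $\Psi$ a monomial in the $\tau_k(E)$. Call a quantity \emph{local} if it depends on the geometry only through $B$, $T_p$, $L_p$, $a$, $m$ and $e_0$. Thus it does not depend on $\cS$, on $\beta$, or on the classes $\gamma_i$.

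\begin{lem}\label{lem:bar}
There are local polynomials $R_J^*$, depending on $\Psi$ and on $(k_i)_{i\in J}$, such that
\begin{equation}\label{eq:barblowup}
 \langle\overline{\Phi\Psi}\rangle^{X'_a}_{\beta_m}=\langle\overline{\Phi^*}\rangle^X_\beta\,,\qquad
 \Phi^*=\sum_{J\subset I}\gamma_J\,\Phi_{I\setminus J}\,R^*_J(\pt)\,.
\end{equation}
The insertion $\Phi^*$ has the properties listed in Proposition~\ref{prop:blowup}\textup{(i)}. For $a=0$ and $\Psi=1$, the normalized version of \eqref{eq:barblowup} holds with $\Phi^*$ of the form stated in Proposition~\ref{prop:blowup}\textup{(ii)}.
\end{lem}

\begin{proof}
On $\cS'$ we have
\[
 \Delta_{\cS'}=\Delta_\cS-E\boxtimes E\,,\qquad[p]=c_1(T_p)E-E^2\,,\qquad\gamma\,E=(p^*\gamma)E\,.
\]
The Chern classes of $X'_a$ differ from those of $X$ by local polynomials in $E$ without constant term. Hence a block of $\overline{\Phi\Psi}$ indexed by $U\subset I$ is the pull-back of the same block on $X$, plus $\gamma_U$ times a local exceptional insertion. A block that contains a factor of $\Psi$ has only the second kind of term.

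Now apply \eqref{eq:GWblowup}. If one marking of a pulled-back block is restricted to $p$, the diagonal places its other markings at $\pt$. Summing over the untouched blocks, we obtain
\[
 \langle\overline{\Phi\Psi}\rangle^{X'_a}_{\beta_m}=\sum_{J\subset I}\gamma_J\,\langle\overline{\Phi_{I\setminus J}}\;R'_J(\pt)\rangle^X_\beta
\]
with local $R'_J$. Likewise, separating the blocks that contain a factor $\tau_k(\pt)$ gives
\[
 \overline{\Phi\,R(\pt)}=\sum_{J\subset I}\gamma_J\,\overline{\Phi_{I\setminus J}}\;(\mathsf K_JR)(\pt)
\]
for local linear operators $\mathsf K_J$. By \eqref{eq:degK}, $\mathsf K_\varnothing$ rescales each monomial by a power of $\ri u$, up to terms of smaller size, so it is invertible. For $J\ne\varnothing$, the operator $\mathsf K_J$ raises the size by less than $|\Phi_J|$. We define $R_J^*$ recursively by $R'_J=\sum_{J=J_1\sqcup J_2}\mathsf K_{J_1}R^*_{J_2}$. This proves \eqref{eq:barblowup}. The properties in (i) are inherited from the $R_J$.

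In the normalized case we need a sharper bound. By \eqref{eq:degK}, the exceptional part of a block $\tau_{\hat\alpha}(\Delta_*\Kt_{\alpha,\hat\alpha})$ satisfies
\[
 \|\cdot\|\le|\hat\alpha|-\ell(\hat\alpha)+2(\ell(\hat\alpha)-1)+\deg\Kt_{\alpha,\hat\alpha}=|\alpha|-2\ell(\alpha)+1<|\alpha|\,.
\]
In a pulled-back block, a marking $\tau_k$ restricted to $p$ contributes $k$ to \eqref{eq:bound}, which is less than its size. So for $J\ne\varnothing$ both $R'_J$ and $R^*_J$ have size less than $m+|\Phi_J|$. Finally, $R^{(m)}=R^*_\varnothing=\mathsf K_\varnothing^{-1}\widehat R_\varnothing$. For $m=0$ it is a constant by \eqref{eq:bound}, and the empty partition shows that this constant is $1$. For $m\ge1$ we use Lemma~\ref{lem:unit}.
\end{proof}

\subsection{Stable pairs and the proof of Proposition~\ref{prop:blowup}}
On $X'_a$ we have $d_{\beta_m}=d_\beta-(a+1)m$. In view of Lemma~\ref{lem:bar}, part (i) reduces to the vanishing of
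\begin{equation}\label{eq:PTdiff}
 \sP_{\beta_m}(X'_a;\Phi\Psi)-(-\ri u)^{-(a+1)m}\,\sP_\beta(X;\Phi^*)\in H^*(B)\otimes\Bbbk\,.
\end{equation}
Let $\mathcal H_e$ be the localized equivariant cohomology of $\Hilb^e(D/B)$. It is a free $H^*(B)$-module with a perfect residue pairing. The degeneration formula for pairs has the same shape as \eqref{eq:degen}. It writes \eqref{eq:PTdiff} as
\[
 q^{-d_\beta/2}\sum_{J\subset I}\gamma_J\sum_{e\le e_0}\bigl(v_e(\Phi_{I\setminus J}),\,\Xi_{J,e}\bigr)\,,
\]
where $v_e$ is the relative series of $X'_0/D$ in class $\beta-eE$ and the classes $\Xi_{J,e}\in\mathcal H_e\otimes\Bbbk$ are local. We show that $\Xi_{J,e}=0$, by induction on $|J|$ and $e$.

Since these classes are local, we may test them on $X=W$ and $\beta=e\ell$, with $e\le e_0$. After splitting $T_p$, both $W$ and $W'_a$ are bundles of toric threefolds associated with a principal torus bundle. Their invariants are Taylor expansions of the toric ones at $(s_1,s_2,t)=(0,0,1)$, so they satisfy \eqref{eq:desc}. By Lemma~\ref{lem:bar}, the difference \eqref{eq:PTdiff} vanishes for $W$.

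Take $\Phi=\Theta_J\Phi_\infty$, where $\Phi_\infty$ is a product of descendents of classes supported on the divisor at infinity. These classes restrict to zero at $p$. By induction,
\[
 \bigl(v_e(\Phi_\infty),\,\Xi_{J,e}\bigr)=0\,.
\]
The class $e(\ell-E)$ is $e$ times the ruling of the $\bP^1$-bundle $W'_0\to D$. For minimal Euler characteristic, the relative moduli space is $\Hilb^e(D/B)$ and is unobstructed. So the leading $q$-coefficient of $v_e(\Phi_\infty)$ is an arbitrary monomial in the tautological classes $\pi_*(\ch_{k+2}(\cO_{\mathcal Z})H^b)$, where $\mathcal Z$ is the universal subscheme.

Tautological classes generate the cohomology of $\Hilb^e(\bP^1\times\bP^1)$ \cite{LQW}. The Nakajima basis shows that this cohomology surjects onto that of $\Hilb^e(\bP^1\times\bC)$. By Leray--Hirsch, the vectors $v_e(\Phi_\infty)$ span $\mathcal H_e(\!(q)\!)$. Hence $\Xi_{J,e}=0$, which proves (i).

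For (ii), apply the same argument to the combination $\sum_i\frac{(-\kappa)^i}{i!}(-\ri u)^{m+i}\,\delta_{\beta_{m+i}}(X'_0;\Phi)$, using the normalized form of Lemma~\ref{lem:bar}.\qed

\section{Local surfaces}\label{sec:surfaces}

This section proves Theorem~\ref{thm:desc}. We begin with positive line bundles and no insertions, remove the positivity on fibered surfaces, and then use Proposition~\ref{prop:blowup} to produce all descendents.

\subsection{Positive line bundles}
Pardon's theorem \cite[Thm.~1.7]{Par} concerns a smooth family of threefolds, not necessarily proper. Consider the space of compact $1$-cycles in its fibers all of whose components have $c_1\ge0$. Pairing the two virtual classes with any compactly supported cohomology class on this space gives series that satisfy the correspondence \eqref{eq:desc}.

\begin{lem}\label{lem:pardon}
Suppose that $(L-K_{\cS/B})\cdot C\ge0$ for each component $C$ of each effective cycle of class $\beta$ in a fiber of $\cS$. Then $\delta_\beta(X;1)=0$.
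\end{lem}

\begin{proof}
Let $\mathcal Y$ be the space of cycles of class $\beta$ in the fibers of $X$. A compact curve in $X$ is finite over its image in $\cS$, so all components of these cycles have $c_1\ge0$. The fixed locus of $\mathcal Y$ is proper. Both series are therefore obtained by pushing the virtual classes to one equivariant Borel--Moore homology group of $\mathcal Y$ and applying the same residue map to $H^*(B)$. For large $n$, this group is an ordinary Borel--Moore homology group of the cycle space of the family $\Tot(L\boxtimes\cO(1))$ over $B\times\bP^n$. Every linear form on it is given by a compactly supported cohomology class, so Pardon's theorem applies.
\end{proof}

\subsection{Twisting by a fiber}
Call $\beta$ \emph{horizontal} if there is a surjection from $\cS$ to a smooth projective curve which contracts no component of an effective cycle of class $\beta$, and which has a fiber $\Sigma$ that is smooth over $B$. For $N\in\bZ$, put $X_N=\Tot_\cS L(N\Sigma)$.

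A sequence $(x_N)_{N\in\bZ}$ in a $\Bbbk$-module is \emph{recurrent} if it is killed by a polynomial in the shift operator whose leading and constant coefficients are units of $\Bbbk$. Recurrent sequences are closed under sums and under multiplication by polynomials in $N$. A recurrent sequence that vanishes for large $N$ vanishes identically.

\begin{lem}\label{lem:recurrent}
If $\beta$ is horizontal, then $N\mapsto\delta_\beta(X_N;\Phi)$ is recurrent for every insertion $\Phi$ on $\cS$.
\end{lem}

\begin{proof}
The insertion $\overline\Phi$ depends polynomially on $N$. So it suffices to treat each theory separately, with a fixed monomial insertion. This monomial is a coefficient of $\Phi(\xi)=\prod_i(1+\xi_i\tau_{k_i}(\gamma_i))$, where $\xi_i^2=0$.

Let $M_N$ be the operator on relative conditions defined by the total space of $L|_\Sigma\boxtimes\cO(N)$ over $\Sigma\times\bP^1$. We take it relative to two fibers, in class $(\Sigma\cdot\beta)[\bP^1]$, with insertion $\Phi(\xi)|_\Sigma$. It acts on a finite-dimensional vector space over $\bC(\!(q)\!)$ or $\bC(\!(u)\!)$. Degenerating $\bP^1$ gives $M_{N+N'}=M_NM_{N'}$. Modulo the $\xi_i$, the leading term of $M_0$ comes from trivial covers, or from pairs of minimal Euler characteristic, and is the identity; compare \cite{BP,OP}. So the idempotent $M_0$ is invertible and equals $1$. Hence $M_1$ is invertible and $M_N=M_1^N$.

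The normal bundle of $\Sigma$ is trivial. Degenerate $\cS$ by attaching a tube and a cap along $\Sigma$, and place the twist on the tube. Since $\beta$ is horizontal, only multiples of $[\bP^1]$ occur in these two pieces. The series of $X_N$ is therefore $(v,M_1^Nv')$, with $v$ and $v'$ independent of $N$. The normalizing factors are exponential in $N$. The claim follows from the Cayley--Hamilton theorem.
\end{proof}

\subsection{Horizontal classes}

\begin{prop}\label{prop:horizontal}
If $\beta$ is horizontal, then $\delta_\beta(\Tot_\cS L;\Phi)=0$ for all $L$ and $\Phi$.
\end{prop}

\begin{proof}
Starting from $\cS_0=\cS$ and $B_0=B$, form the tower of universal blow-ups
\[
 B_{n+1}=\cS_n\,,\qquad\cS_{n+1}=\mathrm{Bl}_\Delta\bigl(\cS_n\times_{B_n}B_{n+1}\bigr)\longrightarrow B_{n+1}\,.
\]
Thus $\cS_n$ is obtained from $\cS\times_BB_n$ by blowing up $n$ sections in succession. Let $E_1,\dots,E_n$ be the total transforms of the exceptional divisors. For $\mathbf a,\mathbf m\in\bZ^n$, put
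\[
 X^{(n)}_{\mathbf a,N}=\Tot_{\cS_n}L\bigl(N\Sigma-\textstyle\sum_ia_iE_i\bigr)\,,\qquad
 X^{(n)}=X^{(n)}_{0,0}\,,\qquad\beta_{\mathbf m}=\beta-\sum_im_iE_i\,.
\]
We prove that $\delta_{\beta_{\mathbf m}}(X^{(n)};\Phi)=0$ for all $n$, $\mathbf m$ and $\Phi$.

\smallskip\noindent\emph{No insertions.}
Fix $n$ and $\mathbf m$. Applying Proposition~\ref{prop:blowup}(i) $n$ times gives
\begin{equation}\label{eq:iterate}
 \delta_{\beta_{\mathbf m}}\bigl(X^{(n)}_{\mathbf a,N};1\bigr)
 =(-\ri u)^{-\sum_i(a_i+1)m_i}\,\delta_\beta\bigl(X_N\times_BB_n;\Phi_{\mathbf a,N}\bigr)\,.
\end{equation}
All the insertions $\Phi_{\mathbf a,N}$ lie in one finite-dimensional $\bC(\!(u)\!)$-vector space. They are polynomial in $N$, and their coordinates lie in $\bC[\mathbf a](\!(u)\!)$.

Suppose that
\begin{equation}\label{eq:cone}
 a_i+1\ge\sum_{i'>i}(a_{i'}+1)\qquad\text{for all }i\,.
\end{equation}
An irreducible exceptional curve in a fiber of $\cS_n$ has class $E_i-\sum_{i'\in U}E_{i'}$ with $U\subset\{i+1,\dots,n\}$. The first Chern class of the threefold has degree $a_i+1-\sum_{i'\in U}(a_{i'}+1)\ge0$ on it. All other components of cycles of class $\beta_{\mathbf m}$ meet $\Sigma$ positively, and they lie in finitely many classes. By Lemma~\ref{lem:pardon}, \eqref{eq:iterate} vanishes for large $N$. By Lemma~\ref{lem:recurrent}, it vanishes for $N=0$.

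The vectors $\mathbf a$ satisfying \eqref{eq:cone} are Zariski dense. A linear form that kills the corresponding $\Phi_{\mathbf a,0}$ therefore kills $\Phi_{0,0}$, as one sees on each power of $u$. So $\Phi_{0,0}$ lies in their span, and $\delta_{\beta_{\mathbf m}}(X^{(n)};1)=0$.

\smallskip\noindent\emph{Descendents.}
We argue for all $n$ and $\mathbf m$ at once, by induction on the size of a monomial and, for fixed size, by descending induction on its length. Consider $\Phi\,\tau_{m-1}(\gamma)$ on $\cS_n$, with $m\ge1$. Base change to $B_{n+1}$, and let $p$ be the diagonal section. By induction, the discrepancy $\delta$ of $X^{(n+1)}$ vanishes on $\Phi$ in all the classes under consideration. Proposition~\ref{prop:blowup}(ii) then gives a relation on $X^{(n)}\times_{B_n}B_{n+1}$.

Apart from $\Phi\,\tau_{m-1}(\pt)$, each term of this relation has smaller size, or the same size and greater length. These terms vanish by the K\"unneth formula and induction. Since the remaining coefficient is a unit,
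\[
 \delta_{\beta_{\mathbf m}}\bigl(X^{(n)}\times_{B_n}B_{n+1};\;\Phi\,\tau_{m-1}(\pt)\bigr)=0\,.
\]
Multiply by $\gamma/t\in H^*(B_{n+1})$ and push forward to $B_n$. This replaces $\pt$ by $\gamma$ and completes the induction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:desc}}

\subsubsection{Surfaces}
Let $H$ be very ample on $S$. Curves of degree at most $H\cdot\beta$ form a bounded family, and containing a given curve imposes at least $k+1$ conditions on $|kH|$. For large $k$, no member of a general pencil in $|kH|$ therefore contains such a curve. Let $\widetilde S\to\bP^1$ be the blow-up of the base points of this pencil. The exceptional curves $E_i$ are sections, so every class $\beta-\sum_im_iE_i$ is horizontal. By Proposition~\ref{prop:horizontal}, $\delta$ vanishes on $\Tot_{\widetilde S}L$ in all these classes.

We now blow down the $E_i$ one at a time. At each step, Proposition~\ref{prop:blowup}(ii) with $m=0$ and induction on the size show that $\delta$ still vanishes. At the end we have $\delta_\beta(\Tot_SL;\Phi)=0$ for all $\Phi$.

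\subsubsection{Curves}
Let $t_2,t_3$ be the weights on $\cL_2,\cL_3$, and suppose first that $\deg\cL_2<0$. Let $\cS\to\bP^n$ be the family of ruled surfaces obtained as the projective completion of $\cL_2\boxtimes\cO(1)$ over $C\times\bP^n$, and let $L=\cL_3$. The zero section has negative self-intersection, so its $d$-th multiple is the only effective cycle in its class. This class is horizontal for $\cS\to C$.

Proposition~\ref{prop:horizontal} now gives \eqref{eq:desc} for the local curve at $t_3=1$, modulo $t_2^{n+1}$. For a fixed homogeneous insertion, all coefficients of both series lie in one finite-dimensional space of homogeneous rational functions of $t_2,t_3$. Indeed, they are residues of classes in a single equivariant Borel--Moore homology group of the cycle space. Taking $n$ large therefore proves \eqref{eq:desc} itself.

For arbitrary $\cL_2$, choose a point $x\in C$. The proof of Lemma~\ref{lem:recurrent} applies to the threefolds $\Tot_C\cL_2(-Nx)\oplus\cL_3$, with tubes $\Tot_{\bP^1}\cO(-N)\oplus\cO$ and ground field $\bC(t_2,t_3)$. The sequence of discrepancies is recurrent and vanishes for large $N$, so it vanishes for $N=0$.\qed

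\appendix

\section{Series of the resolved conifold}\label{sec:conifold}

We prove Propositions~\ref{prop:algebraic} and~\ref{prop:polylog}. By the mirror theorem \cite{Giv98}, the restriction of the $J$-function to the fixed point $0$, without its exponential prefactor, is
\[
 J^0(z)=1+\sum_{k\ge0}\frac{a_k^0}{z^{k+2}}
 =\sum_{d\ge0}Q^d\,\frac{\prod_{i=0}^{d-1}(s_2-iz)(s_3-iz)}{d!\,z^d\prod_{i=1}^d(s_1+iz)}\,.
\]
The series $J^\infty$ is obtained by replacing $s$ with $\sigma(s)$. With $\theta=Q\frac{d}{dQ}$, the quantum differential equation is the hypergeometric equation
\begin{equation}\label{eq:hyper}
 \theta\Bigl(\theta+\frac{s_1}z\Bigr)J^0=Q\Bigl(\theta-\frac{s_2}z\Bigr)\Bigl(\theta-\frac{s_3}z\Bigr)J^0\,.
\end{equation}

\subsection{Algebraicity}

\begin{proof}[Proof of Proposition~\ref{prop:algebraic}]
Let $\epsilon_4=\epsilon+l_4$ and $\epsilon_5=-\epsilon+l_5$. The stable pair series is known for the full torus \cite[\S4]{KOO}:
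\[
 \log\sum_dQ^d\ch\ZPT_d=\sum_{d\ge1}\frac{Q^d}{d\,\varsigma(d\epsilon_4)\,\varsigma(d\epsilon_5)}\,.
\]
Its part of total degree $2g-2$ in $\epsilon_4,\epsilon_5$ is a multiple of $\sum_dd^{2g-3}Q^d$, which is rational for $g\ge2$. The part of the same total degree on the other side is the connected genus-$g$ potential $F_g$ of $X\times\bC^2$. Each coefficient in the proposition involves a single $g$. It suffices to show that the two sides agree for $g\le1$, and that the coefficients of $F_g$ are algebraic for $g\ge2$.

The connected degree-$d$ invariants of $X$ in genus $0$ and $1$ are $1/d^3$ and $1/(12d)$ \cite{GP}. This settles $g=0$. In genus one, $\lambda_1$ is $\frac1{24}$ times the push-forward from the two-pointed genus-zero space, and $\tau_0([p])$ acts as multiplication by $\int_{d[\bP^1]}[p]$. Hence
\[
 \int_{[\Mbar_1(X,d)]^{\vir}}\lambda_1
 =\frac1{24d}\Bigl(\frac{s_2s_3}{s_1}-\frac{(s_2+s_1)(s_3+s_1)}{s_1}\Bigr)=-\frac{c_1}{24d}\,.
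\]
As $\epsilon_4+\epsilon_5=-c_1$, the coefficient of $Q^d$ in $F_1$ is
\[
 \int_{[\Mbar_1(X,d)]^{\vir}}\Bigl(1-\frac{\lambda_1}{\epsilon_4}\Bigr)\Bigl(1-\frac{\lambda_1}{\epsilon_5}\Bigr)
 =\frac1{12d}-\frac{c_1^2}{24d\,\epsilon_4\epsilon_5}=-\frac{\epsilon_4^2+\epsilon_5^2}{24d\,\epsilon_4\epsilon_5}\,,
\]
as required.

For $g\ge2$, treat $\epsilon_4,\epsilon_5$ as independent variables. The equivariant quantum cohomology is semisimple. By the Givental--Teleman formula \cite{Giv01,Tel}, $F_g$ is a rational expression in finitely many coefficients of a formal fundamental solution of the quantum differential equation at $z=0$. Its entries are formal solutions $e^{U/z}\sum_{k\ge0}r_k(Q)z^k$ of \eqref{eq:hyper} and their derivatives under $z\theta$. There are two such solutions, each unique up to a factor independent of $Q$. They are the stationary phase expansions of Euler's integral
\[
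 \int y^{-s_3/z}\,(1-y)^{(s_1+s_3)/z}\,(1-Qy)^{s_2/z}\,\frac{dy}y
\]
at its two non-degenerate critical points. The critical points solve a quadratic equation, and the derivatives of the phase are rational. So the $r_k$ and $\theta U$ are algebraic in $Q$, and hence so is $F_g$. Finally, $\epsilon_4\epsilon_5F_g$ is a polynomial in $\epsilon_4,\epsilon_5$. Differentiating in these variables shows that its coefficients are algebraic as well.
\end{proof}

\subsection{Multiple polylogarithms}

\begin{proof}[Proof of Proposition~\ref{prop:polylog}]
We have $J^p(z)J^p(-z)=1+2\sum_k\rho_{2k}(a^p)z^{-2k-2}$. The first claim is thus the unitarity relation $\sum_pJ^p(z)J^p(-z)/c_3(p)=\sum_p1/c_3(p)$.

For the second claim we expand $J^0$ in iterated integrals, in the manner of \cite{OZ}. Put $\omega_0=dQ/Q$, $\omega_1=dQ/(1-Q)$ and $Y=\theta J^0$. Equation \eqref{eq:hyper} becomes
\[
 dJ^0=Y\omega_0\,,\qquad
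 dY=-\frac{s_1}z\,Y\omega_0+\Bigl(\frac{s_2s_3}{z^2}\,J^0-\frac{c_1}z\,Y\Bigr)\omega_1\,,
\]
with $J^0=1$ and $Y=0$ at $Q=0$. By iteration, $a^0_k$ is a $\bK$-linear combination of iterated integrals of words of length $k+2$ that begin with $\omega_0$ and end with $\omega_1$. The words $\omega_0^{k+1}\omega_1$ and $\omega_0\omega_1^{k+1}$ have coefficients
\begin{equation}\label{eq:coeffs}
 s_2s_3\,\bigl((-s_1)^k,\,(-c_1)^k\bigr)\ \text{ in }a^0_k\,,\qquad
 (s_2+s_1)(s_3+s_1)\,\bigl(s_1^k,\,(-c_1)^k\bigr)\ \text{ in }a^\infty_k\,.
\end{equation}

These iterated integrals multiply by the shuffle product and are linearly independent over $\bC(Q)$ \cite{HPH}, hence over $\bK(Q)$. By Radford's theorem \cite{Rad}, the algebra they generate is a polynomial ring on the Lyndon words of length at least two, graded by length. In a graded polynomial ring, homogeneous elements that are linearly independent modulo decomposables are algebraically independent.

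Every word in a shuffle product of two of our words contains each letter at least twice. So the two coefficients in \eqref{eq:coeffs} vanish on decomposables. For even $k$, this shows that $\rho_k(a^0)$, which equals $a^0_k$ modulo decomposables, is indecomposable. For odd $k$, the two vectors in \eqref{eq:coeffs} are linearly independent, so $a^0_k$ and $a^\infty_k$ are independent modulo decomposables.
\end{proof}

\end{document}
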